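# A rigorous dual cascade for the randomly forced two-dimensional Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct statistically homogeneous, white-in-time forces of compound Poisson type, concentrated at wavenumber one, for which every stationary solution of the damped 2D Navier–Stokes equations has a dual cascade as $\nu=\alpha\to0$. In the limit, friction dissipates all the energy, viscosity dissipates all the enstrophy, and the five third-order flux laws hold with their predicted constants. Nothing is assumed about the solutions. The main step is deterministic: we construct smooth unforced flows whose nearly monochromatic data send almost all their energy to large scales and almost all their enstrophy to small scales.

## 1. Introduction

On the square torus $\mathbb T^2_\lambda$ of side $\lambda$, consider

$$du+(u\cdot\nabla u+\nabla\Pi)\,dt=(\nu\Delta u-\alpha u)\,dt+d\mathcal W,\qquad \nabla\cdot u=0. \tag{1.1}$$

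The process $\mathcal W$ is centred, has stationary independent increments, and takes values in smooth divergence-free fields of zero mean. On tori, $\|\cdot\|$ is the area-normalized $L^2$ norm. Put $\varepsilon_k=\frac12\mathbb E|\widehat{\mathcal W}_k(1)|^2$ and $\omega=\operatorname{curl}u$. Stationary solutions satisfy

$$\alpha\mathbb E\|u\|^2+\nu\mathbb E\|\omega\|^2=\varepsilon:=\sum\varepsilon_k,\qquad \alpha\mathbb E\|\omega\|^2+\nu\mathbb E\|\nabla\omega\|^2=\eta:=\sum|k|^2\varepsilon_k .$$

Write $[f]=f(z+\ell e)-f(z)$. Let $\langle\cdot\rangle$ average over the ensemble, the position $z$ and the unit vector $e$, and set

$$S_\omega=\langle[\omega]^2\,[u]\cdot e\rangle,\qquad S_u=\langle|[u]|^2\,[u]\cdot e\rangle,\qquad S_\parallel=\langle([u]\cdot e)^3\rangle .$$

The dual cascade of Fjørtoft and Kraichnan [1, 2] is expressed by the flux laws of Eyink, Bernard, Lindborg and Yakhot (see [3]):

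$$S_\omega\sim-2\eta\ell,\quad S_u\sim\tfrac14\eta\ell^3,\quad S_\parallel\sim\tfrac18\eta\ell^3\quad(\ell\ll1);\qquad S_u\sim2\varepsilon\ell,\quad S_\parallel\sim\tfrac32\varepsilon\ell\quad(\ell\gg1).$$

### Previous results

Bedrossian, Coti Zelati, Punshon-Smith and Weber [3] derived these laws, for Wiener forcing, from a hypothesis on the solutions called *weak anomalous dissipation*. For $\alpha=\nu$, the case they single out as potentially the most tractable, the hypothesis is

$$\nu\,\mathbb E\|\omega\|^2\to0 .\tag{1.2}$$

Dudley [4] gave necessary and sufficient conditions for the laws. The recent extensions [5, 6] are also conditional. At fixed $\alpha$, the viscous enstrophy dissipation vanishes as $\nu\to0$ [7, 8], so $\alpha$ must tend to zero too.

Unconditional results concern other models: Yaglom's law for passive scalars [9], condensation in a Galerkin-type model [10], and enstrophy dissipation caused by high-frequency transport noise [11]. To my knowledge, neither (1.2) nor the dual flux laws had been proved for any forcing concentrated at unit scale.

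For deterministic flows, Nguyen [12] proved a finite inverse energy transfer near a collapse of three point vortices, which have infinite energy. Shnirelman [13] connected Euler flows by small external forces, with no control on vorticity. Alazard and Said [14] proved generic small-scale creation. None of these gives a complete transfer from a single scale.

### Results

**Theorem 1.** There are sequences $\nu_n=\alpha_n\to0$, $\lambda_n\to\infty$, $\delta_n\to0$, and compound Poisson processes $\mathcal W_n$, translation invariant in law, with

$$\varepsilon=\eta=1,\qquad \sum_k\big||k|^6-1\big|\,\varepsilon_k\le\delta_n, \tag{1.3}$$

such that the following holds. Equation (1.1) has a stationary solution, and every stationary solution satisfies $\nu_n\mathbb E\|\omega\|^2\le\delta_n$ and

$$\Big|\frac{S_\omega}{\ell}+2\Big|+\Big|\frac{S_u}{\ell^3}-\frac14\Big|+\Big|\frac{S_\parallel}{\ell^3}-\frac18\Big|\le C_0\Big(\ell+\frac{\delta_n^{1/2}}{\ell}\Big)\qquad(0<\ell\le1),$$

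$$\Big|\frac{S_u}{\ell}-2\Big|+\Big|\frac{S_\parallel}{\ell}-\frac32\Big|\le C_0\Big(\frac1\ell+\delta_n\ell^2\Big)\qquad(\ell\ge1).$$

Here and below, $C_0$ denotes absolute constants. The two inertial ranges are $\delta_n^{1/2}\ll\ell\ll1$ and $1\ll\ell\ll\delta_n^{-1/2}$. Condition (1.3) implies the assumptions made on the covariance in [3].

Call a field $v$ on a torus *$(K,\delta)$-monochromatic* if $\sum\big||k/K|^6-1\big||\hat v_k|^2\le\delta\|v\|^2$.

**Theorem 2.** For every $\delta>0$ there are $K,T>0$ and a nonzero smooth solution of the unforced Euler equations on $\mathbb T^2$ such that $u(0)$ is $(K,\delta)$-monochromatic and

$$\|P_{\le\delta K}u(T)\|^2\ge(1-\delta)\|u(0)\|^2,\qquad \|P_{\ge K/\delta}\,\omega(T)\|^2\ge(1-\delta)\|\omega(0)\|^2 .$$

Here $P$ denotes Fourier projection. In an infinite channel the transfer is permanent (Theorem 3).

**Scope.** The noise in Theorem 1 is not Gaussian. It is specially designed, depends on $n$, and consists of rare strong kicks. The transfer is nonlocal in scale, and I make no claim about the $k^{-5/3}$ and $k^{-3}$ spectra. The problem for Wiener forcing remains open. Section 6.4 shows that (1.2) fails for another white noise with the same covariance, so no argument using only the covariance can prove it.

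### Idea of the proof

A vortex travels along a channel wall past a very long row of tiny, weak, exactly steady vortex packets. It shears each packet by Darwin's drift [15] and takes the packet's energy by vortex thinning, the mechanism of Kelvin, Orr and Kraichnan [16]. The enstrophy is left behind. The vortex ends with far more energy than it started with.

The difficulty is that energy arrives at a tiny rate $\mu$, so the vortex must stay coherent for a time of order $1/\mu$. For its energy defect $\mathcal E$, orbital stability gives only $\dot{\mathcal E}\lesssim\mu\sqrt{\mathcal E}$, which is not enough. Two cancellations improve this to $\mu\mathcal E$, up to harmless terms: the packets' field is almost steady in the frame of the vortex, and the speed of the vortex is correct to second order.

I use Arnold's energy method in the form of Wan and Pulvirenti [17], modulation as in Weinstein [18], and a monotonicity argument in the style of Martel and Merle [19].

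## 2. The deterministic theorem

Let $S=\mathbb R\times(0,W)$, $z=(x,y)$, $\kappa_0=\pi/W$ and $\kappa=1/W$. The Dirichlet Green function of $S$ is

$$G(z,z')=\frac1{4\pi}\log\frac{\cosh\kappa_0(x-x')-\cos\kappa_0(y+y')}{\cosh\kappa_0(x-x')-\cos\kappa_0(y-y')} .$$

For a vorticity $\sigma$, put $u_\sigma=\nabla^\perp G\sigma$, where $\nabla^\perp=(\partial_y,-\partial_x)$, and $E(\sigma)=\frac12\int\sigma G\sigma$. Away from the diagonal, $G$ and its derivatives are $O(e^{-2\kappa|x-x'|})$. For $|\sigma|\le1$,

$$\|u_\sigma\|_\infty\le C\min\big(\|\sigma\|_\infty,\|\sigma\|_1^{1/2}\big),\qquad \|u_\sigma\|_1\le C\|\sigma\|_1 .\tag{2.1}$$

For $\lambda\in2W\mathbb N$, the *periodization* of $\sigma$ on $\mathbb T^2_\lambda$ is obtained by odd reflection in the walls and summation over the translates $x+\lambda\mathbb Z$.

**Theorem 3.** For every small $\delta>0$ there are $W$ and $C$ with the following property. For all small $r>0$ there is $\omega_0=\rho_0+\zeta_0\in C_c^\infty(S)$, supported in $|x|\le r^{-14}$, with $|\omega_0|\le1$, $|\nabla\omega_0|\le r^{-1}$ and $1\le E(\omega_0)\le C$, such that:

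1. For $\lambda\ge r^{-15}$, the periodized initial velocity is $(r^{-1},3\delta)$-monochromatic.
2. Let $\nu\in\{0,r^{100}\}$, and let $\tilde\nu(t)\in[\nu,2\nu]$ be smooth. Let $\rho$ and $\zeta$ have initial data $\rho_0$ and $\zeta_0$, and let both solve
$$\partial_t\sigma+u\cdot\nabla\sigma=\tilde\nu\Delta\sigma,\qquad\sigma|_{\partial S}=0,\qquad u=u_{\rho+\zeta}.\tag{2.2}$$
Then $\|\rho(t)\|_2^2\le\pi$, and
$$E(\zeta(t))\le2\delta E(\omega_0)\qquad\text{for }r^{-14}\le t\le r^2/\nu .$$

For $\nu=0$ the time interval is infinite.

Sections 3–5 prove this theorem. Constants $C$ may depend on $\delta$ but never on $r$. We put $L=\log^2(1/r)$.

## 3. The travelling vortex

The first lemma is a channel version of the classical vortex pair; compare [20].

**Lemma 4.** There is an absolute constant $p_0$ such that, for $p_0\le p\le p_1:=W/4$, there are numbers $c_p,\gamma_p$ and a domain

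$$A_p=\{(0,p)+\varrho(\cos\theta,\sin\theta):\ \varrho^2<1+2f_p(\theta)\},$$

all depending smoothly on $p$, with the following properties. The domain has area $\pi$ and is even in $x$. With $\omega_p=1_{A_p}$ and $\psi_p=G\omega_p$, the function $\Psi_p=\psi_p-c_py-\gamma_p$ vanishes on $\partial A_p$. With absolute implied constants,

$$\|f_p\|_{C^{20}}+\|\partial_pf_p\|_{C^{20}}=O(p^{-2}),\qquad c_p=\tfrac{\kappa_0}4\cot\kappa_0p+O(p^{-2}),$$

$$\gamma_p=\tfrac12\log p+O(1),\qquad E_*(p):=E(\omega_p)=\tfrac\pi4\log p+O(1).$$

*Proof.* Write $G=-\frac1{2\pi}\log|z-z'|+G_0$. Within distance 3 of $(0,p)$ we have $G_0=\frac1{2\pi}\log p+O(1)$ and $\nabla^kG_0=O(p^{-k})$. So for a domain $A$ of area $\pi$ close to the unit disc about $(0,p)$, the function $G_01_A$ equals a constant plus $\frac{\kappa_0}4\cot(\kappa_0p)\,y+O(p^{-2})$. The derivatives of the remainder obey the same bound.

Let $\mathcal V(f)(\theta)$ be the logarithmic potential of $A$ at the boundary point $z(\theta)$. Then

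$$\partial_\theta\mathcal V=\frac1{2\pi}\int\log|z(\theta+t)-z(\theta)|\;(\mathbf n|z'|)(\theta+t)\cdot z'(\theta)\,dt .$$

Split the logarithm into $\log|e^{it}-1|$ and the logarithm of a difference quotient. This shows that $\mathcal V$ is a smooth map on a neighbourhood of $0$ in $C^{20}$. On the Fourier mode $k\ne0$, $D\mathcal V(0)$ is multiplication by $-\frac12+\frac1{2|k|}$.

Work with functions even in $x$, and take $f\perp1,\sin\theta$. Then $(f,c,\gamma)\mapsto\mathcal V(f)-c\sqrt{1+2f}\sin\theta-\gamma$ is a local diffeomorphism at $0$. The implicit function theorem absorbs the $O(p^{-2})$ remainder and gives the stated estimates. ∎

By the maximum principle, $\Psi_p>0$ in $A_p$ and $\Psi_p<0$ outside. On $\partial A_p$ we have $|\nabla\Psi_p|=\frac12+O(1/p)$. Hence

$$|\Psi_p|\ge C^{-1}\min(1,\operatorname{dist}(\cdot,\partial A_p)).\tag{3.1}$$

Let $P(p)=\int y\,\omega_p$, and let $V$ be the normal velocity of $\partial A_p$ as $p$ varies. Since $\oint V=0$,

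$$P'=\pi+O(p^{-2}),\qquad E_*'=\oint\psi_pV=c_pP'>0 .$$

For the same reason there is a function $\varphi_p\in C^3_c(B((0,p),3))$, odd in $x$ and smooth in $p$, such that

$$\nabla^\perp\varphi_p\cdot\mathbf n=V\ \text{ on }\partial A_p,\qquad \varphi_p=-x+O(1/p)\ \text{ in }C^1(B((0,p),2)).$$

For an integrable function $0\le\rho\le1$, put $\sigma=\rho-\omega_p$ and

$$N=\int|\Psi_p||\sigma|,\quad m=-\int\sigma,\quad I=-\int y\sigma,\quad Q[g]=\int\rho\,(u_\rho-c_pe_1)\cdot\nabla g .$$

**Lemma 5.** The constant $p_0$ can be chosen so that, if $\int\varphi_p\rho=0$ and $N$ is small depending on $W$, then:

(a) $\|\sigma\|_1\le CN^{1/2}$ and $|Q[g]|\le CN^{1/2}\|\nabla g\|_\infty$.

(b) $E_*(p)-E(\rho)=N+\gamma_pm+c_pI-E(\sigma)$, where $0\le E(\sigma)\le\frac34N+C(m^2+I^2)$.

(c) $|Q[\varphi_p]|\le C(N+|m|+|I|)$.

*Proof.* (a) The first bound follows from (3.1) and $|\sigma|\le1$. The second follows from (2.1), because $Q$ vanishes when $\rho=\omega_p$.

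(b) The identity holds because $\sigma\Psi_p\le0$.

For the inequality, use the coordinates $\theta$ and $q=\frac12(\varrho^2-1)-f_p(\theta)$, whose area element is $dq\,d\theta$. Put $w=N^{1/4}$, $\sigma_1=\sigma1_{|q|\le w}$ and $\sigma_2=\sigma-\sigma_1$. Then $\|\sigma_2\|_1\le CN^{3/4}$ and $E(\sigma_2)\le CN^{9/8}$.

Let $\iota$ denote any quantity bounded by $C_0/p_0+o_{N\to0}(1)$. Put $a(\theta)=\int\sigma_1\,dq$ and $\bar a(\theta)=\int|\sigma_1|\,dq$. In the collar, $|\Psi_p|\ge(\frac12-\iota)|q|$. Also $|\sigma|\le1$, and $\sigma$ has the sign of $q$. Therefore

$$\|a\|_2^2\le(4+\iota)N,\qquad\|\bar a\|_2^2\le C_0N .$$

In the collar, $G$ equals $-\frac1{2\pi}\log|e^{i\theta}-e^{i\theta'}|$, plus a constant, plus

$$O\big(p^{-1}+w+\log(1+w/|e^{i\theta}-e^{i\theta'}|)\big).$$

By Schur's test, this remainder contributes at most $\iota N$ to $E(\sigma_1)$. The main kernel has eigenvalue $1/(2|k|)$ on mode $k$, so the modes $|k|\ge2$ contribute at most $\frac18\|a\|_2^2$.

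The zeroth mode of $a$ is $O(|m|+N^{3/4})$. Testing $\sigma$ against $y-p$ and $\varphi_p$ shows that the modes $\pm1$ are at most $\iota N^{1/2}+C(|m|+|I|)$. Thus $E(\sigma_1)\le(\frac12+\iota)N+C(m^2+I^2)$. The triangle inequality for $E^{1/2}$ gives (b).

(c) Integration by parts gives

$$\int\omega_p\,u_\sigma\cdot\nabla\varphi_p=-\oint VG\sigma=-\int\sigma\,\partial_p\psi_p .$$

Hence

$$Q[\varphi_p]=-\int\sigma\big(\partial_p\Psi_p+\nabla^\perp\varphi_p\cdot\nabla\Psi_p\big)+c_p'I+\gamma_p'm+\int\sigma\,u_\sigma\cdot\nabla\varphi_p .$$

The function in parentheses is bounded and Lipschitz. It vanishes on $\partial A_p$, as one sees by differentiating $\Psi_p|_{\partial A_p}=0$ in $p$. By (3.1), the first term is $O(N)$. After symmetrization, the last term is a quadratic form with bounded kernel, so it is $O(\|\sigma\|_1^2)$. ∎

In the frame of the vortex, the velocity is $b_p=u_{\omega_p}-c_pe_1$. Its flow $\Theta_\tau$ conserves $\mathcal H_p=y-\psi_p/c_p$.

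**Lemma 6.** For $0<h<W$, the set $\{\mathcal H_p=h\}$ is a single regular streamline running from $x=+\infty$ to $x=-\infty$. Parametrize it by $z(\tau)$, with $z(\tau)=(-c_p\tau,h)+o(1)$ as $\tau\to-\infty$. Let $\dot M=\nabla b_p(z(\tau))M$ with $M(-\infty)=\mathrm{Id}$. Then

$$M(+\infty)=\begin{pmatrix}1&s\\0&1\end{pmatrix},$$

and $|s|\to\infty$ as $h\to0$, uniformly in $p\in[p_0,p_1]$.

*Proof.* The horizontal sections of $A_p$ are centred intervals. Both $G$ and the Poisson kernel decrease strictly in $|x-x'|$. So for $x>0$ we have $\partial_x\mathcal H_p>0$ in $S$, and $\partial_x\partial_y\mathcal H_p(x,0)>0$.

Outside $A_p$, $\nabla\psi_p$ differs from the field of a point vortex by $O(p^{-2}\log p)$. On $x=0$ this gives

$$\partial_y\psi_p=\frac{\kappa_0\sin\kappa_0p}{2(\cos\kappa_0y-\cos\kappa_0p)}+O(p^{-2}\log p).$$

For large $p_0$, this exceeds $c_p$ below the patch and is less than $c_p$ above it. These monotonicity properties give the description of the level sets. They also show that the only critical points in $\{\mathcal H_p\ge0\}$ are two nondegenerate saddles on $y=0$.

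The passage preserves height and shifts $x$ by $c_p\mathcal T(h)$, where $\mathcal T$ is the time delay. So $s=c_p\mathcal T'(h)$.

Near a saddle, write $\mathcal H_p=yg$ and use $(g,y)$ as coordinates. The time spent in the box $0<g,y<a$ is $\int_{h/a}^a\mathcal J(g,h/g)\,dg/g$, with $\mathcal J$ smooth and positive. Its $h$-derivative is $-h^{-1}(\mathcal J(0,0)+O(a))$. The rest of the delay is smooth up to $h=0$. Fixing $a$ small proves the claim. ∎

## 4. The packets and the initial data

### The packet

Take a nonzero radial Schwartz function with Fourier support in a thin annulus about $|k|=1$. Cut it off radially inside $B(0,d/2)$, apply $\Delta^4$, and call the result $F$. Put

$$Z=-\Delta\big(F(\cdot-de_1)-F(\cdot+de_1)\big).$$

Then $Z$ is a steady Euler vorticity with compactly supported stream function, and its moments of order below 10 vanish. Its energy spectrum is proportional to $|k|^2|\hat F|^2\sin^2(dk_1)$. For a thin enough annulus and large $d$, the mean of $||k|^6-1|$ against this spectrum is at most $\delta$. Fix such a $Z$.

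For $M\in SL_2(\mathbb R)$, the energy of $Z\circ M^{-1}$ in the plane is

$$e(M)=-\frac1{4\pi}\iint\log|M(a-a')|\,Z(a)Z(a')\,da\,da'=\frac1{8\pi^2}\int\frac{|\hat Z(k)|^2}{|M^{-T}k|^2}\,dk .$$

For the shear in Lemma 6, the denominator is $k_1^2+(k_2-sk_1)^2$. Since $|\hat Z|\le C|k_1|(1+|k|)^{-3}$, dominated convergence gives $e\to0$ as $|s|\to\infty$.

We can therefore choose first $W$ large and then $h$ small so that

$$E_*(p_0+1)\le\delta E_*(p_1-1),\qquad e(M(+\infty))\le\delta\, e(\mathrm{Id})\quad\text{for all }p .\tag{4.1}$$

### The ideal passage

Let $\mathcal K(z)=(-y,x)/(2\pi|z|^2)$. Define the symmetric matrix $B(M)$ by

$$B(M):H=\frac12\iint\mathcal K(M(a-a'))\cdot HM(a-a')\,Z(a)Z(a')\,da\,da'\qquad(H\text{ symmetric}).$$

Since $Z$ is steady, $B(\mathrm{Id})=0$. Differentiating the formula for $e$ gives

$$\tfrac d{d\tau}e(M(\tau))=-B(M(\tau)):\nabla^2\psi_p(z(\tau)).\tag{4.2}$$

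Define

$$\Lambda_\tau(g)=\int_{-\infty}^\tau B(M(s)):\nabla^2(g\circ\Theta_{\tau-s})(z(s))\,ds,\qquad \phi_p(z)=c_p\int_{\mathbb R}\Lambda_\tau(G(z,\cdot))\,d\tau .$$

The derivatives of $b_p$ decay exponentially along the streamline. So those of $\Theta$ are bounded there, and $|\Lambda_\tau(g)|\le C(1+|\tau|)(|\nabla g|+|\nabla^2g|)(z(\tau))$. Differentiating in $p$ costs only powers of $|\tau|$. Thus $\phi_p$ is smooth in $(p,z)$ on $\{\mathcal H_p<h\}$, and it vanishes on $y=0$.

We claim that

$$-\int\omega_p\,\partial_x\phi_p=e(\mathrm{Id})-e(M(+\infty)).\tag{4.3}$$

The left side equals $c_p\int\Lambda_\tau(\partial_x\psi_p)\,d\tau$. Since $\frac d{d\tau}\Lambda_\tau(y)=-\Lambda_\tau(\partial_x\psi_p)$, this is $-c_p\Lambda_\infty(y)$. On the other hand, $\psi_p-c_py$ is invariant under $\Theta$, so (4.2) gives $\Lambda_\tau(\psi_p-c_py)=e(\mathrm{Id})-e(M(\tau))$. Letting $\tau\to\infty$ proves (4.3).

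### The initial data

Put

$$\xi=r^5,\qquad \mu=\xi^2r^{7/2}=r^{27/2},\qquad x_j=2L+j\sqrt r,\qquad z_j=(x_j,h),$$

$$\zeta_0=\sum_{j=1}^{j_*}\zeta_j^0,\qquad\zeta_j^0=\xi Z\Big(\frac{z-z_j}r\Big).$$

Choose $j_*$ so that

$$E(\zeta_0)=\mu j_*\sqrt r\,e(\mathrm{Id})=E_*(p_1-1)-E_*(p_0+1)+o(1).\tag{4.4}$$

Let $\rho_0$ be a radial mollification of $\omega_{p_0+1}$ at scale $\sqrt r$. The stream function of $\zeta_0$ vanishes near $\operatorname{supp}\rho_0$, so $E(\omega_0)=E_*(p_1-1)+o(1)$. The size and support conditions of Theorem 3 hold.

To prove part 1, consider the autocorrelation of the periodized velocity at separation $ra$, with $a$ fixed. For small $r$, all cross terms between different packets, and between a packet and $\rho_0$, vanish.

By Lévy's continuity theorem, the normalized energy spectrum in the variable $rk$ converges to a mixture of the spectrum of $Z$ and an atom at $0$. By (4.1), the atom has mass at most $\delta$. Sixth moments converge too, since $r^6\|\nabla^2\rho_0\|_2^2\to0$. This proves part 1.

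## 5. Proof of Theorem 3, part 2

Let $\zeta_j$ solve the linear equation (2.2) with datum $\zeta_j^0$. The maximum principle gives $0\le\rho\le1$, $\int\rho\le\pi$ and $|\zeta|\le C\xi$. Throughout, $\nu t\le r^2$.

### Step 1. Modulation

Let $c_*=\min c_p$. Fix $L_0\ge10$ such that $|u_{\omega_p}|\le c_*/20$ for $|x|\ge L_0-1$. We track the vortex by a position $X(t)$ and a height $p(t)$. From now on, functions with subscript $p$ are translated by $X(t)e_1$.

Let $\chi$ be smooth and nondecreasing, equal to 0 on $(-\infty,0]$ and to 1 on $[1,\infty)$. Put

$$X_*=x_{j_*}+3L,\qquad Y=X-L-\tfrac12(X-X_*)_+,\qquad\rho_c=\chi(x-Y)\rho .$$

Define $(X,p)$ by $X(0)=0$, $p(0)=p_0+1$ and

$$P'(p)\,\dot p=\int\rho_cu_2,\qquad\int\rho\,\varphi_p=0 .\tag{5.1}$$

The second condition holds at $t=0$ by parity. Its time derivative determines $\dot X$, because $\int\rho\,\partial_x\varphi_p$ is close to $-\pi$ while $\rho$ is close to $\omega_p$.

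Let $N,m,I,Q$ refer to $\rho_c$; note that $m\ge0$. Set

$$D=N+m,\qquad\bar D(t)=r+\sup_{s\le t}D(s),\qquad\mathcal E=E_*(p)-E(\rho_c).$$

Initially $m=I=0$ and $\mathcal E\le N\le Cr$. We work on the maximal interval where

$$p\in[p_0,p_1],\qquad D\le r^{1/2}.\tag{5.2}$$

Put $v=u-u_{\rho_c}=u_\zeta+u_{\rho-\rho_c}$. By (2.1) and Lemma 5(a),

$$\|u-u_{\omega_p}\|_\infty\le Cr^{1/8},\qquad\int\rho_c|v|\le C(m+\xi).\tag{5.3}$$

Since $\int\rho_c\,\partial_xG\rho_c=0$, we get $|\dot p|\le C(D+r^2)$.

Let $g_p$ be a $C^2$ function, smooth in $p$, that vanishes on $\partial S$ and for $|x-X|\ge L_0+1$. Then

$$\frac d{dt}\int\rho\,g_p=Q[g_p]+(c_p-\dot X)\int\rho\,\partial_xg_p+O(D+r^2).\tag{5.4}$$

Taking $g_p=\varphi_p$ and using Lemma 5(a) gives $|\dot X-c_p|\le Cr^{1/4}$. Hence

$$\dot X\ge\dot Y\ge\tfrac25c_*,\qquad\text{and}\qquad|u|\le\tfrac1{10}c_*\ \text{ where }|x-X|\ge L_0-1 .\tag{5.5}$$

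Let $T$ be the time at which $X=X_*$; below, "$t\le T$" means "while $X\le X_*$". This phase lasts at most $C/\mu\le r^{-14}$.

If $g$, $\nabla g$ and $\Delta g$ are bounded, then

$$\int g\,\partial_t\rho_c=\int\rho_c\,u\cdot\nabla g-\int g\,d\Sigma_t+O(\nu).\tag{5.6}$$

Here $\Sigma_t$ is the sum of $(\dot Y-u_1)\chi'\rho\,dz$ and the wall flux $\tilde\nu\chi|\partial_{\mathbf n}\rho|$. It is a nonnegative measure by (5.5). Taking $g=1$ and $g=y$ gives

$$m=\int_0^t\!\!\int d\Sigma_s\,ds+O(r^2),\qquad I=\int_0^t\!\!\int y\,d\Sigma_s\,ds+O(r^2).$$

So $-Cr^2\le I\le Wm+Cr^2$. Lemma 5(b),(c) and (5.4) now yield

$$D\le C(\mathcal E+r^2),\qquad|\dot p|+|\dot X-c_p|\le C(D+r^2).\tag{5.7}$$

### Step 2. The vortex does not touch the packets

Equation (2.2) is the Fokker–Planck equation of the diffusion with drift $u$ and diffusivity $\tilde\nu$, killed at the walls. Call a path *regular* if its martingale part oscillates by at most $\nu^{1/4}$ on every unit time interval. Irregular paths have probability at most $C\nu^{-1}\exp(-\nu^{-1/2}/C)$.

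Call a quantity *negligible* if it is $O(\exp(-\nu^{-1/3}))$; for $\nu=0$ this means zero. The parts of $\rho$ and $\zeta_j$ carried by irregular paths have negligible mass and, by (2.1), negligible velocity. Such terms remain smaller than every power of $r$ after multiplication by $\nu^{-1}\exp(r^{-14})$, and we omit them. Let $\rho'$ be the part of $\rho$ carried by regular paths.

We claim that on $\operatorname{supp}\rho'$,

$$x-X\le L_0,\qquad\text{and}\qquad\mathcal H_p\le h/2\ \text{ if }x-X\ge-5L.\tag{5.8}$$

The first assertion follows from (5.5). For the second, note from (5.3) that on each unit time interval a regular path follows an orbit of $b_p$ up to $O(r^{1/8})$. Initially $\mathcal H_p<0$ on $\operatorname{supp}\rho_0$, and crossing the band $h/4\le\mathcal H_p\le h/2$ takes time at least $r^{-1/8}/C$. But by Lemma 6 and (5.5), a path in this band reaches $x-X=-6L$ within time $CL$, and it never returns to $x-X\ge-5L$. This proves (5.8).

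### Step 3. The packets survive until the vortex arrives

Evolve the stream function of each radial bump by the planar heat equation with diffusivity $\tilde\nu$, and cut it off radially between the radii $3rd/4$ and $rd$. Call the resulting vorticity $\zeta^\sharp=\sum\zeta_j^\sharp$.

For $t\le r^{-14}$, $\zeta^\sharp$ is a steady Euler state at each instant, and it solves the heat equation up to a negligible error. Also $|\zeta^\sharp-\zeta_0|\le r^{80}$. So $w=\zeta-\zeta^\sharp$ satisfies, up to a negligible error,

$$(\partial_t+u\cdot\nabla-\tilde\nu\Delta)w=-(u_\rho+u_w)\cdot\nabla\zeta^\sharp .$$

For $t\le T$, let $w_*=\sup_{s\le t}\|e^{\kappa(x-X)}w\|_\infty$. By (5.8), the right side is at most $C(\xi/r)(1+w_*)e^{-\kappa(x-X)}$. By (5.5), on $x\ge X+L_0$,

$$(\partial_t+u\cdot\nabla-\tilde\nu\Delta)e^{-\kappa(x-X)}\ge\tfrac14\kappa c_*e^{-\kappa(x-X)} .$$

Elsewhere we use $|w|\le C\xi$. The comparison principle gives $w_*\le C\xi+C(\xi/r)(1+w_*)$, so $w_*\le1$. Thus

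$$|u-u_{\zeta^\sharp}|\le Ce^{-\kappa(x-X)}\qquad\text{for }x\le r^{-14}.$$

Let $t_j$ be the time at which $X=x_j-L$. Recall that $e^{-\kappa L}$ is smaller than every power of $r$. For $t\le t_j$, the regular paths of $\zeta_j$ therefore stay in $B(z_j,Cr)$. The equation for $\zeta_j-\zeta_j^\sharp$ gives

$$\|\zeta_j(t)-\zeta_j^0\|_{L^1\cap L^\infty}\le r^{50}\qquad(t\le t_j).\tag{5.9}$$

### Step 4. The passage of one packet

Let $\Phi_{s,t}$ be the flow of $u_{\rho'}$. For $t\ge t_j$ with $X-x_j\le3L$, put

$$z_j(t)=\Phi_{t_j,t}(z_j),\qquad M_j(t)=\nabla\Phi_{t_j,t}(z_j),\qquad\bar\zeta_j=\zeta_j^0\circ\Phi_{t_j,t}^{-1}.$$

Before time $t_j$, set $z_j(t)=z_j$.

As in Step 2, $\mathcal H_p(z_j(t))=h+O(Lr^{1/8})$ and $|z_j(t)-z_j|\le C$. By (5.8), $\rho'$ vanishes on a ball of fixed radius about $z_j(t)$. On a smaller ball,

$$|\nabla^ku_{\rho'}|\le C_k\big(e^{-\kappa|x_j-X|}+r^{1/4}\big).$$

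The time integral of the right side is bounded. This has three consequences:

- All derivatives of $\Phi$ are bounded near the trajectory.
- Distinct centres stay at distance at least $\sqrt r/C$.
- The regular paths of $\zeta_j$ stay in $B(z_j(t),Cr)$. Once $X-x_j\ge3L$, they stay in $\{x\le X-2L\}$, by (5.5).

The equation for $\zeta_j-\bar\zeta_j$ has a source of size $O(\xi^2/r)$ on a set of area $O(r^2)$. Hence

$$\|\zeta_j-\bar\zeta_j\|_\infty\le CL\xi^2/r,\qquad\|\zeta_j-\bar\zeta_j\|_1\le CL\xi^2r .\tag{5.10}$$

Now suppose $|x_j-X|\le L$. We claim that on $B(z_j(t),Cr)$,

$$u-u_{\rho'}=\mathcal K*\bar\zeta_j+O(\xi r^3).\tag{5.11}$$

Waiting packets are handled by (5.9), since $u_{\zeta_i^0}$ vanishes outside its own discs. Packets with $X-x_i\ge3L$ are at distance at least $L/2$, so their field is smaller than every power of $r$. There remain $O(L/\sqrt r)$ packets. For each $i\ne j$, the vanishing moments give $u_{\bar\zeta_i}=O(\xi r^{12}r^{-11/2})$. They also bound the contribution of $G_0\bar\zeta_j$ by $C\xi r^{12}$. Finally, the errors (5.10) contribute $O(L^2\xi r^{7/2})$ in total. This proves (5.11).

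Let $g$ be smooth near $z_j(t)$, with its $C^{10}$ norm taken there, and put $g_s=g\circ\Phi_{s,t}$. Then

$$\frac d{ds}\int\zeta_jg_s=\int\zeta_j(u-u_{\rho'})\cdot\nabla g_s+\tilde\nu\int\zeta_j\Delta g_s .$$

By (5.9) and the vanishing moments, the value of $\int\zeta_jg_s$ at $s=t_j$ is $O(\xi r^{12}\|g\|_{C^{10}})$. Insert (5.10) and (5.11), symmetrize the quadratic term, and expand about $z_j(s)$. This gives

$$\frac1{\xi^2r^4}\int\zeta_j(t)\,g=\int_{t_j}^tB(M_j(s)):\nabla^2g_s(z_j(s))\,ds+O(Lr\|g\|_{C^{10}}).\tag{5.12}$$

We compare this with the ideal passage. Freeze $p=p(t)$ and $\bar D=\bar D(t)$, and put

$$\tau_j=\frac{X(t)-x_j}{c_p},\qquad\mathfrak w(s)=e^{-\kappa(x_j-X(s))_+}.$$

For $t_j\le s\le t$, (5.7) gives

$$|p(s)-p|+|X(s)-X(t)-c_p(s-t)|\le CL^2\bar D\le\bar D^{1/2}.$$

So $\rho'(s)$ differs from the uniformly travelling patch by $O(\bar D^{1/2})$ in $L^1$. By (5.8), near the packet the two velocities and their derivatives differ by $O(\bar D^{1/2}\mathfrak w(s))$.

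Now apply Gronwall's inequality, whose coefficients have bounded time integral. The trajectory and the first two derivatives of the flow differ from their ideal values by $O((1+|\tau_j|)\bar D^{1/2})$. For $M_j(s)$, this bound gains a factor $\mathfrak w(s)$, apart from an initial error $O(e^{-\kappa L/2})$.

Moreover $B(M_j(s))=O(\mathfrak w(s))$, because $B(\mathrm{Id})=0$, and $\int_{t_j}^t\mathfrak w\le C(1+|\tau_j|)$. Thus (5.12) becomes, in coordinates centred at $X(t)$,

$$\frac1{\xi^2r^4}\int\zeta_j(t)\,g=\Lambda_{\tau_j}(g)+O\big((1+|\tau_j|)^2\bar D^{1/2}\|g\|_{C^{10}}\big).\tag{5.13}$$

### Step 5. The field of the whole row

Let $\vartheta_p$ be a cutoff, smooth in $(p,z)$, equal to 1 near $\{|x-X|\le L_0,\ \mathcal H_p\le h/2\}$ and supported in $\{|x-X|\le L_0+1,\ \mathcal H_p\le3h/4\}$. Put $\tilde\psi=\vartheta_pG\zeta$.

For $z\in\operatorname{supp}\vartheta_p$, apply (5.13) to $G(z,\cdot)$ and $\nabla_zG(z,\cdot)$. Near packet $j$, their $C^{10}$ norms are $O(e^{-\kappa c_*|\tau_j|})$. The packets with $|x_j-X|>L$ contribute $O(r^{30})$ in total. The others form a Riemann sum for $\mu\phi_p$ with step $\sqrt r/c_p$. Therefore

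$$\|\tilde\psi-\mu\vartheta_p\phi_p\|_{C^1}\le C\mu\bar D^{1/2}\qquad\text{when }x_1+L\le X\le x_{j_*}-L .\tag{5.14}$$

The remaining times $t\le T$ have measure $O(L)$, and at those times $\|\tilde\psi\|_{C^1}\le C\mu$. For $t>T$ we set $\tilde\psi=0$.

### Step 6. Closing the bootstrap

We first show that

$$\int_0^t\!\!\int\rho_c\,|v-\nabla^\perp\tilde\psi|\le Cr+Cr^{1/4}\bar D(t).\tag{5.15}$$

There are three contributions.

*The packets, for $t\le T$.* By (5.8), $u_\zeta=\nabla^\perp\tilde\psi$ on the regular part of $\rho_c$, except in the zone $-L\le x-X\le-L_0$. Each regular path spends time at most $CL$ in that zone. The contribution is $O(L\xi)$.

*The packets, for $t>T$.* By (5.5), their regular paths lie at least $L/2+c_*(t-T)/4$ to the left of $Y$. The contribution is $O(e^{-\kappa L/2})$.

*The vorticity $\rho-\rho_c$ shed by the vortex.* Let $\chi_1=(1+e^{-\kappa(x-Y)})^{-1}$. On $\operatorname{supp}\rho_c$ we have $|u_{\rho-\rho_c}|\le Cm^{1/2}\partial_x\chi_1$. By (5.5),

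$$\frac d{dt}\int\chi_1\rho\le-\frac{c_*}4\int\rho\,\partial_x\chi_1+Ce^{-\kappa(X-Y)}+C\nu .$$

The last two terms have time integral $O(r^2)$, because $X-Y\ge L$ always, and $X-Y$ grows linearly after $T$. Also $\pi-C\bar D\le\int\chi_1\rho\le\pi$. Hence $\int_0^t\!\int\rho\,\partial_x\chi_1\le C\bar D$. Since $m^{1/2}\le r^{1/4}$, this proves (5.15).

Next, (5.1), (5.6) and $E_*'=c_pP'$ give

$$\dot{\mathcal E}=-\int\rho_c\,v\cdot\nabla(G\rho_c-c_py)+\int G\rho_c\,d\Sigma_t+O(\nu).$$

On $\operatorname{supp}\Sigma_t$ we have $G\rho_c\le Cr^{1/8}$, and the time-integrated mass of $\Sigma$ is $m+O(r^2)$. If $v$ is replaced by $\nabla^\perp\tilde\psi$, the first term becomes $Q[\tilde\psi]$. So by (5.15),

$$\mathcal E(t)\le Cr+Cr^{1/8}\bar D(t)+\int_0^tQ[\tilde\psi]\,ds .$$

When (5.14) applies, Lemma 5(a), (5.4) and (5.7) give the key identity

$$Q[\tilde\psi]=\mu\,Q[\vartheta_p\phi_p]+O(\mu\bar D)=\mu\frac d{dt}\int\rho\,\vartheta_p\phi_p+O(\mu\bar D).$$

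The total derivative and the exceptional times contribute $O(\mu L)$. Using (5.7) once more,

$$\bar D(t)\le Cr+C\mu\int_0^{\min(t,T)}\bar D\,ds .$$

Since $\mu T\le C$, Gronwall's inequality gives $\bar D\le Cr$. This improves the second condition in (5.2).

Finally, $\frac d{dt}E_*(p)=c_p\int\rho_cv_2$. By (5.14), (5.15) and (4.3),

$$E_*(p(t))=E_*(p_0+1)+\mu\int_0^t1_{\{x_1\le X\le x_{j_*}\}}\,\dot X\,\big(e(\mathrm{Id})-e(M(+\infty))\big)\,ds+o(1).$$

By (4.1) and (4.4), $p$ stays in $[p_0+1-o(1),\,p_1-1+o(1)]$. So (5.2) holds for all $t\le r^2/\nu$.

For $t\ge T$, the same formula gives

$$E(\rho)=E_*(p)+o(1)\ge(1-\delta)E(\omega_0)-o(1).$$

The total energy does not increase, and $|\int\rho\,G\zeta|\le C\xi$. Therefore $E(\zeta)\le\delta E(\omega_0)+o(1)$. This proves Theorem 3. ∎

## 6. Proofs of Theorems 1 and 2

### 6.1. Proof of Theorem 2

Take $\nu=0$ and $T=r^{-14}$ in Theorem 3. On $[0,T]$ the solution is smooth and its velocity decays exponentially in $x$. Its periodization therefore solves the Euler equations up to a force exponentially small in $\lambda$. By the energy method, it is exponentially close in $L^2$ to the true periodic solution as $\lambda\to\infty$.

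For the periodized fields,

$$\|P_{>k}u\|\le k^{-1}\|\rho\|+\|u_\zeta\|,\qquad\|P_{<k}\omega\|\le\|\rho\|+k\|u_\zeta\| .$$

Use these with $k=\delta^{1/4}/r$ and $k=\delta^{-1/4}/r$ respectively. For small $r$, the right sides are at most $C_0\delta^{1/2}\|u(0)\|$ and $C_0\delta^{1/4}\|\omega(0)\|$.

Energy and enstrophy are conserved, so the theorem follows after rescaling the torus and renaming $\delta$. ∎

### 6.2. Anomalous dissipation

Fix $\delta$, let $r$ be small, and take $\nu=r^{100}$. Choose $\lambda\in2W\mathbb N$ comparable to $Lr^2/\nu$. Let $U$ be the periodized initial velocity from Theorem 3, and put

$$K=\frac{\|\operatorname{curl}U\|}{\|U\|}=\frac{1+O(\delta)}r,\qquad\alpha=\nu K^2,\qquad t_*=\frac1{2\alpha}\le\frac{r^2}\nu .$$

For a field $v$, let $\mathcal D(v)=\nu\int_0^\infty\|\omega\|^2dt$, computed along the unforced solution of (1.1) with datum $v$. The energy balance gives $\mathcal D(v)\le\frac12\|v\|^2$.

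**Lemma 7.** If $\|v-U\|\le e^{-L/\alpha}$, then $\mathcal D(v)\le C_0\sqrt\delta\,\|U\|^2$.

*Proof.* In Theorem 3, write $E_0=E(\omega_0)$. Combine the enstrophy balance for $\zeta$ with $\|\zeta\|_2^4\le2E(\zeta)\|\nabla\zeta\|_2^2$. This gives

$$\|\zeta(t)\|_2^2\le\min\Big(\frac{C_0E_0}{r^2},\ \frac{2\delta E_0}{\nu(t-r^{-14})_+}\Big).$$

Since $\|\rho\|_2^2\le\pi$, the sum $\omega=\rho+\zeta$ satisfies $\nu\int_0^{r^2/\nu}\|\omega\|_2^2\,dt\le C_0\sqrt\delta\,E_0$.

Put $t'=(1-e^{-\alpha t})/\alpha$, and choose $\tilde\nu(t')=\nu e^{\alpha t}$ for $t\le t_*$. Then $\bar\omega(t)=e^{-\alpha t}\omega(t')$ solves the damped equation on $S$, and

$$\nu\int_0^{t_*}\|\bar\omega\|_2^2\,dt\le C_0\sqrt\delta\,E_0 .$$

The velocity is bounded, so comparison gives $|\bar\omega|\le e^{C/\alpha-|x|}$. Hence the periodized velocity $\bar u$ solves the damped equation up to a force $\operatorname{div}R$, with $\|R\|_\infty\le Ce^{-\kappa\lambda/4}$.

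Local parabolic estimates bound the vorticity gradient by $r^{-C}$. The logarithmic Biot–Savart estimate then gives $\|\nabla\bar u\|_\infty\le C\log(1/r)$. For the solution $u$ with datum $v$, the energy method yields

$$\nu\int_0^{t_*}\|\nabla(u-\bar u)\|^2dt\le e^{C\log(1/r)/\alpha}\big(e^{-2L/\alpha}+e^{-\kappa\lambda/4}\big)=o(\|U\|^2).$$

So $\nu\int_0^{t_*}\|\operatorname{curl}u\|^2dt\le C_0\sqrt\delta\,\|U\|^2$. Since $e^{2\alpha t}\|\operatorname{curl}u\|^2$ is nonincreasing, the integral over $[t_*,\infty)$ is at most the integral over $[0,t_*]$. ∎

Now define the noise by

$$\mathcal W(t)=\sum_{0<s_i\le t}U(\cdot-a_i).$$

The $s_i$ form a Poisson process of rate $\beta=\alpha^2/L^2$. The $a_i$ are independent and uniform on $\mathbb T^2_\lambda$. This noise is centred and homogeneous, with

$$\varepsilon_k=\tfrac\beta2|\hat U_k|^2,\qquad\varepsilon=\tfrac\beta2\|U\|^2,\qquad\eta=K^2\varepsilon .$$

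A stationary measure exists by the Krylov–Bogolyubov argument. Every stationary solution, extended to negative times, satisfies

$$\|u(t)\|\le\|U\|\sum_{s_i\le t}e^{-\alpha(t-s_i)},$$

and the analogous bound holds for $\|\omega\|_\infty$. So all moments of these norms are finite.

The probability of a kick during the last $2L/\alpha^2$ units of time is at most $2/L$. Markov's inequality, applied to the earlier kicks, then gives

$$\mathbb P\big(\|u\|>e^{-L/\alpha}\big)\le3/L .$$

The state just before a Poisson kick has the stationary law and is independent of the kick. By Lemma 7 and translation invariance,

$$\nu\mathbb E\|\omega\|^2\le\beta\,\mathbb E\,\mathcal D\big(u+U(\cdot-a)\big)\le\beta\Big(C_0\sqrt\delta\,\|U\|^2+\mathbb E\|u\|^2+\frac3L\|U\|^2\Big)\le C_0\sqrt\delta\,\varepsilon .$$

The last step uses $\mathbb E\|u\|^2\le\varepsilon/\alpha=o(\|U\|^2)$.

Now take $K^{-1}$ as the unit of length and $\eta^{-1/3}$ as the unit of time. Then $\varepsilon=\eta=1$, and the side of the box is $K\lambda\to\infty$. The viscosity and the friction both become $\alpha\eta^{-1/3}$. Since $\|U\|^2\ge1/(C\lambda)\ge\alpha/(CL)$,

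$$\alpha^3/\eta\le Cr^2L^3\to0\qquad(r\to0).$$

Let $\delta\to0$ along a sequence, taking $r$ small enough each time. This gives (1.3) and $\nu_n\mathbb E\|\omega\|^2\le\delta_n$, with $\delta_n=C_0\sqrt\delta$.

### 6.3. The flux laws

Put $d_k=\nu(1+|k|^2)\mathbb E|\hat u_k|^2$ and $\mathfrak t_k=\varepsilon_k-d_k$. The kicks are centred, so Itô's formula shows that $\mathfrak t_k$ is the mean nonlinear transfer out of mode $k$, exactly as for Wiener forcing. In particular,

$$\sum\mathfrak t_k=\sum|k|^2\mathfrak t_k=0 .$$

This balance is the only way the noise enters the Kármán–Howarth–Monin relations of [3, §2.2]. In Fourier variables they read

$$S_\omega=-2\ell\sum|k|^2\mathfrak t_k\,j_1(\ell|k|),\qquad S_u=-2\ell\sum\mathfrak t_k\,j_1(\ell|k|),\qquad S_\parallel=-\tfrac32\ell\sum\mathfrak t_k\,j_2(\ell|k|).$$

Here, in terms of Bessel functions,

$$j_1(s)=\frac{2J_1(s)}s=1-\frac{s^2}8+O(s^4),\qquad j_2(s)=\frac{8J_2(s)}{s^2}=1-\frac{s^2}{12}+O(s^4).$$

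*Large scales.* Let $\ell\ge1$. By (1.3), $\sum\varepsilon_k|j_i(\ell|k|)|\le C_0(\ell^{-1}+\delta_n)$. Also $\sum d_k=1$, and

$$\sum d_k|1-j_i(\ell|k|)|\le C_0\sum d_k\min(1,\ell^2|k|^2)\le C_0\ell^2\,\nu\mathbb E\|\omega\|^2 .$$

This gives the two inverse laws.

*Small scales.* Let $\ell\le1$, and let $q$ be any of

$$j_1(s),\qquad\frac{8(1-j_1(s))}{s^2},\qquad\frac{12(1-j_2(s))}{s^2}.$$

Each satisfies $|q(s)-1|\le C_0s$ and $|q(s)|\le C_0\min(1,1/s)$. Hence $\sum|k|^2\varepsilon_kq(\ell|k|)=1+O(\ell)$. By Cauchy–Schwarz and $\nu\mathbb E\|\nabla\omega\|^2\le1$,

$$\sum|k|^2d_k|q(\ell|k|)|\le C_0\big(\delta_n+\delta_n^{1/2}/\ell\big).$$

Since $\sum\mathfrak t_k=0$, this gives the three direct laws. Theorem 1 is proved. ∎

### 6.4. The covariance does not determine the cascade

Keep $\nu_n$, $\lambda_n$ and $(\varepsilon_k)$ fixed. Replace the kicks by plane waves

$$2\beta^{-1/2}\frac{k^\perp}{|k|}\cos(k\cdot z+\theta),$$

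arriving at rate $\beta$, where $k$ has law $(\varepsilon_k)$ and $\theta$ is uniform. The covariance is unchanged.

Each plane wave decays as an exact solution, with $\mathcal D=\beta^{-1}|k|^2/(1+|k|^2)$. By the energy method, it amplifies perturbations by at most $\exp(\beta^{-1/2}/\nu_n)$. As $\beta\to0$, the state before a kick has norm at most $\exp(-\beta^{-2/3})$ with probability tending to one, and the time to the next kick tends to infinity in probability. Hence

$$\liminf_{\beta\to0}\ \nu_n\mathbb E\|\omega\|^2\ge\sum\varepsilon_k\frac{|k|^2}{1+|k|^2}=\frac12+O(\delta_n).$$

So (1.2) fails for this white noise, although its covariance is that of Theorem 1.
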